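\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{outline}{Outline}
\newtheorem*{claim}{Claim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cs}{\operatorname{cs}}

\title[Ribbon cobordism is well-founded]{Rational homology ribbon cobordism is well-founded on irreducible 3-manifolds with $b_1>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every descending chain of ribbon rational homology cobordisms between closed irreducible 3-manifolds with positive first Betti number is eventually constant, and that simplicial volume is monotone along such cobordisms. Both statements also hold for ribbon concordance of knots. This answers two questions of Gordon.
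\end{abstract}

\maketitle

\section{Introduction}

Agol \cite{Ag22} proved that ribbon concordance is a partial order on knots. His method was carried over to irreducible 3-manifolds by Friedl, Misev and Zentner \cite{FMZ}, and to aspherical ones by Huber \cite{Hu}. Ghanem \cite{Gh} has since treated all closed oriented 3-manifolds, settling a conjecture of Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}. In this paper we show that, on a large class of 3-manifolds, this partial order has no infinite strictly descending chains.

For closed, connected, oriented 3-manifolds $Y_0$ and $Y_1$, the notation $Y_1\geq Y_0$ means that there is a \emph{ribbon $\Q$-homology cobordism} $W$ from $Y_0$ to $Y_1$. That is, $W$ arises from $Y_0\times[0,1]$ by attaching 1-handles and 2-handles, its outgoing boundary is $Y_1$, and $H_*(W,Y_0;\Q)=0$. We denote simplicial volume by $\|Y\|$.

Let $\M$ be the class of closed, connected, oriented 3-manifolds in which every prime summand has $b_1>0$ or simplicial volume zero. It contains all irreducible manifolds with $b_1>0$ and all graph manifolds.

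\begin{theorem}\label{thm:main}
The order $\geq$ is well-founded on $\M$. That is, if $Y_1\geq Y_2\geq\cdots$ all lie in $\M$, then from some index on the $Y_n$ are orientation-preservingly homeomorphic.
\end{theorem}

Antisymmetry corresponds to sequences of period two, and we use it in the proof. The new content lies in the next two theorems.

\begin{theorem}\label{thm:volume}
If $Y_1\geq Y_0$ and $Y_0\in\M$, then $\|Y_1\|\geq\|Y_0\|$.
\end{theorem}

\begin{theorem}\label{thm:finite}
Let $Y$ be any closed, connected, oriented 3-manifold and let $v\in\R$. Up to homeomorphism, only finitely many $Y_0$ satisfy $Y\geq Y_0$ and $\|Y_0\|=v$.
\end{theorem}

These results answer Questions 6.4 and 6.2 of Gordon \cite{Go}. We write $E(K)$ for the exterior of a knot $K\subset S^3$, and $K\geq J$ if there is a ribbon concordance whose exterior is built on $E(J)$ and ends in $E(K)$.

\begin{corollary}\label{cor:knots}
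If $K\geq J$, then $\|E(K)\|\geq\|E(J)\|$. Every sequence of knots $K_1\geq K_2\geq\cdots$ is eventually constant.
\end{corollary}

Agol and Ren \cite{AR} proved both statements for fibered knots. Baldwin, Hanselman and Sivek \cite{BHS}, continuing \cite{BS}, proved that any knot has only finitely many fibered predecessors. We do not prove that all sets of predecessors are finite, and our volume argument does not apply to rational homology spheres. The following therefore remains open.

\begin{question}
Does Theorem~\ref{thm:volume} hold for all $Y_0$? By the argument of Section~\ref{sec:main}, this would make $\geq$ well-founded on all closed oriented 3-manifolds.
\end{question}

Our substitute for a fibration is the following notion. A finitely generated group has \emph{level $0$} if it is free. For an ordinal $\alpha>0$, it has \emph{level at most $\alpha$} if it has a homomorphism $\phi$ to $\Z$ such that every finitely generated subgroup of $\ker\phi$ has level less than $\alpha$. A group that has a level is called \emph{resolvable}.

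\begin{theorem}\label{thm:resolvable}
The fundamental group of a closed, orientable, irreducible 3-manifold with $b_1>0$ is resolvable.
\end{theorem}

\begin{remark}
Averaging bounded cocycles over an infinite cyclic cover is the idea of \cite{AR}. We iterate it transfinitely, and at the bottom we apply the theorem of Gerstenhaber and Rothaus, as in \cite{Go,DLVW}. Theorem~\ref{thm:resolvable} owes much to Howie's towers of cyclic covers \cite{Ho} and to Agol's method of cutting up guts in covers \cite{Ag08}. A permanence problem of a similar flavor occurs in Son's proof that one-relator groups are sofic \cite{Son}, which we do not use.
\end{remark}

\begin{outline}
Section~\ref{sec:prep} collects the results that we need. Section~\ref{sec:volume} derives Theorem~\ref{thm:volume} from Theorem~\ref{thm:resolvable}, and Section~\ref{sec:finite} proves Theorem~\ref{thm:finite}. Theorem~\ref{thm:main} and Corollary~\ref{cor:knots} follow in Section~\ref{sec:main}. The last section proves Theorem~\ref{thm:resolvable}.
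\end{outline}

\section{Preparations}\label{sec:prep}

\begin{theorem}[Gerstenhaber, Rothaus \cite{GR}]\label{thm:GR}
A system of $m$ equations with coefficients in a compact connected Lie group has a solution in that group, provided that the matrix of exponent sums of the unknowns has rank $m$.
\end{theorem}

The next statement combines \cite[Proposition 2.1]{DLVW} and \cite[Proposition 2.2]{FMZ}.

\begin{proposition}\label{prop:basic}
Let $W$ be a ribbon $\Q$-homology cobordism from $Y_0$ to $Y_1$. Then $\pi_1(Y_1)\to\pi_1(W)$ is surjective, every homomorphism $\pi_1(Y_0)\to U(r)$ extends to $\pi_1(W)$, and $[Y_0]=[Y_1]$ in $H_3(W;\Z)$.
\end{proposition}

A flat unitary bundle $E$ over a closed oriented 3-manifold $N$ has a Chern--Simons invariant $\cs(E)\in\R/\Z$, associated with the class $c_1^2-2c_2$ \cite{CS}. It is the value on $[N]$ of a cohomology class of the discrete unitary group. It is additive under direct sums and locally constant on the representation variety. For the line bundle given by $\xi\in H^1(N;\Z/D)$ it equals
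\begin{equation}\label{eq:link}
\pm\tfrac1D\langle\xi\cup\delta\xi,[N]\rangle,
\end{equation}
where $\delta$ is the integral Bockstein. Up to sign, this is the self-linking number of the torsion class $\delta\xi$.

\begin{lemma}\label{lem:bounds}
Fix $Y$. Let $N$ be a connected summand of some $Y_0$ with $Y\geq Y_0$, and let $N'\to N$ be a possibly disconnected cover of degree $d$.
\begin{enumerate}
\item We have $b_1(N')\leq Cd$, where $C$ depends only on $Y$.
\item The invariants $\cs(E)$ of flat $U(r)$-bundles over $N'$ lie in a finite set that depends only on $Y$, $d$ and $r$.
\item The exponent of the torsion of $H_1(N';\Z)$ is bounded in terms of $Y$ and $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pulling back along the degree one map $Y_0\to N$, we may assume in (1) and (2) that $N=Y_0$. Let $W$ be the cobordism.

(1) Extend the permutation representation of the cover over $W$, and write $h^i$ for the dimensions of twisted cohomology. There are as many 1-handles as 2-handles, so $h^2(W,Y_0)=h^1(W,Y_0)\leq d+h^1(W)$. If $\pi_1(Y)$ has $g$ generators, then $h^1(W)\leq gd$. Hence
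\[ b_1(N')=h^1(Y_0)\leq h^1(W)+h^2(W,Y_0)\leq(2g+1)d. \]

(2) Let $E'$ be the pushforward of $E$ to $Y_0$. By Proposition~\ref{prop:basic}, $\cs(E')$ is also the invariant of a flat $U(dr)$-bundle over $Y$. There are finitely many such values, as the representation variety has finitely many components. On the principal $S_d$-cover associated with $N'$, the bundle $E'$ splits into $d$ pullbacks of $E$ along covers of degree $(d-1)!$. Thus $d!\cs(E)=d!\cs(E')$.

(3) By (2) and \eqref{eq:link}, a fixed integer $m>0$ kills all self-linking numbers. Then $2m$ kills the linking form, which is nondegenerate.
\end{proof}

Let $v_3$ be the volume of the regular ideal tetrahedron. By geometrization and \cite{So,Th}, $v_3\|Y\|$ is the total volume of the hyperbolic JSJ pieces of the prime summands of $Y$. Closed hyperbolic summands count as pieces.

\begin{lemma}\label{lem:wellordered}
The set of simplicial volumes of closed oriented 3-manifolds is well-ordered. For each value, there are only finitely many possible lists of hyperbolic pieces.
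\end{lemma}

\begin{proof}
By J{\o}rgensen and Thurston \cite{Th}, the volumes of hyperbolic 3-manifolds form a well-ordered set, and each is attained finitely often. In particular, a volume bound limits the number of pieces. Both claims follow, since a sequence of $j$-tuples in a well-ordered set has a subsequence that is nondecreasing in each entry.
\end{proof}

A finite cover of a JSJ piece is \emph{$k$-characteristic} if each of its boundary tori covers the corresponding torus $T$ with subgroup $k\,\pi_1(T)$. Suppose that we are given $k$-characteristic covers of all pieces of $N$. Take copies of them with the same total degree over each piece. Then any matching of the lifts of the two sides of each JSJ torus produces a cover of $N$.

\begin{lemma}\label{lem:char}
Let $P$ be a JSJ piece with nonempty boundary.
\begin{enumerate}
\item Any finite cover of $P$ is covered by a $k$-characteristic cover of $P$, for all sufficiently divisible $k$.
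\item If $P$ is hyperbolic, it has a $k$-characteristic cover for almost all primes $k$.
\item If $P$ is Seifert fibered, it has a $k$-characteristic cover for every $k\geq7$. If the base orbifold $O$ has $\chi(O)<0$, the cover can be chosen as $\Sigma\times S^1$, of degree $d$, with $2\operatorname{genus}(\Sigma)\geq d\,|\chi(O)|/7k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) see \cite[Section 3]{PW} and \cite[Section 4]{DLW}, and for (2) see \cite[Lemma 4.1]{He}. In (3), the twisted $I$-bundle over the Klein bottle is covered by $T^2\times I$, so let $\chi(O)<0$. The orbifold $O$ has at most $6|\chi(O)|$ boundary circles. Capping them with cone points of order $k$ gives a closed orbifold $\widehat O$ with $\chi(\widehat O)\leq\chi(O)/7$. Fill $P$ correspondingly, killing $k$-th powers of section curves. Pull the result back to an orientable surface covering $\widehat O$, chosen so that the Euler number of the resulting circle bundle is divisible by $k$. Take a $k$-fold fiberwise cover and remove the fillings.
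\end{proof}

We conclude with sutured manifolds $(M,R_-,R_+)$, whose sutures are always annuli. If $M$ is taut, then it is irreducible and $R_\pm$ are $\pi_1$-injective and norm minimizing. Decomposing a taut $M$ along a maximal family of product discs and $\pi_1$-injective product annuli yields products and taut non-products. The latter are the \emph{guts} of $M$, and sutured manifolds arising in this way are called \emph{reduced}.

\begin{theorem}[Gabai]\label{thm:gabai}
Connected reduced sutured manifolds have a complexity, with values in a well-ordered set, with the following property. Let $M$ be such a manifold and let $0\neq\theta\in H^1(M;\Z)$. Then there is a decomposition $M\rightsquigarrow M'$ along a $\pi_1$-injective surface $T$ dual to $\theta$ such that:
\begin{enumerate}
\item $M'$ is taut, and its guts have smaller complexity than $M$;
\item no circle in $\partial T\cap R_\pm$ is null-homotopic;
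\item no nonempty union of components of $T$ vanishes in $H_2(M,\partial M)$.
\end{enumerate}
\end{theorem}

The surface is provided by \cite[Theorem 3.13]{Ga83} and \cite[Theorem 2.6]{Sch}. By \cite[Lemma 0.4]{Ga87} one may discard a maximal null-homologous union of components, which gives (3). The drop in complexity is proved in \cite[Section 4]{Ga83}; see also \cite[Theorem 3.5]{FK}.

\section{Proof of Theorem \ref{thm:volume}}\label{sec:volume}

Call a finite CW pair $(X,K)$ \emph{independent} if the cells of $X\setminus K$ have dimension at most two and $H_2(X,K;\Q)=0$. Neither space need be connected. A real singular 3-cocycle on $K$ \emph{extends to $X$} if it is the restriction of a cocycle on $X$ with values in $[-1,1]$. By Tychonoff's theorem, this property passes to pointwise limits. A cocycle is \emph{extendable} if it extends to $X$ for every independent pair $(X,K)$.

\begin{lemma}\label{lem:cyclic}
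Let $c$ be a 3-cocycle on $K$ and let $\psi\in H^1(K;\Z)$. Suppose that $p^*c$ is extendable for every map $p\colon K'\to K$ from a finite complex with $p^*\psi=0$. Then $c$ is extendable.
\end{lemma}

\begin{proof}
Let $(X,K)$ be independent. Since $H^2(X,K;\Q)=0$, a positive multiple of $\psi$ extends to $X$. Let $(\widetilde X,\widetilde K)$ be the associated $\Z$-cover. Its relative boundary map in degree two is a matrix over $\Q[t^{\pm1}]$ that is injective at $t=1$, and hence injective. Thus $(X',X'\cap\widetilde K)$ is independent for every finite subcomplex $X'\subset\widetilde X$.

By hypothesis and compactness, the pullback of $c$ has an extension to $\widetilde X$ with values in $[-1,1]$. These extensions form a compact convex set on which the deck group acts. The Markov--Kakutani theorem gives a fixed point, which descends to $X$.
\end{proof}

For four points on a Riemann sphere, let $V$ be the signed volume of the ideal tetrahedron they span, divided by $v_3$. This is a M\"obius invariant cocycle with values in $[-1,1]$. It vanishes if two points agree or all four lie on a circle. It is continuous at every quadruple that does not have three equal entries.

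Let $N$ be closed, oriented and irreducible with $\|N\|>0$. If $N$ is not hyperbolic, let $\T$ be the Bass--Serre tree of its JSJ decomposition. A vertex $v$ over a hyperbolic piece has a sphere at infinity $S_v$, on which the edges at $v$ mark distinct cusp points. If $N$ is hyperbolic, let $\T$ be a star with center $v$, whose edges mark the points of a free $\pi_1(N)$-orbit in $S_v=\partial\mathbb H^3$. In both cases we call such vertices \emph{hyperbolic}.

For any edge $e$, let $p_v(e)\in S_v$ be the point marked by the first edge on the way from $v$ to the midpoint of $e$. Put
\[ b(e_0,\dots,e_3)=\sum_{v\text{ hyperbolic}}V\big(p_v(e_0),\dots,p_v(e_3)\big). \]
Given four distinct edges, choose a vertex $u$ minimizing the sum of the distances to their midpoints, and call it a \emph{center}. No branch of $\T$ at $u$ contains three of the edges. So at every other vertex some branch contains two of them, and only $u$ can contribute to the sum. Hence $b$ is an invariant cocycle with values in $[-1,1]$.

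Triangulate $N$ so that the JSJ tori are subcomplexes. Choose an equivariant function $\lambda$ from the universal cover $\widetilde N$ to the edges of $\T$, constant on open simplices, as follows. It sends each lift of a JSJ torus to its edge, and every other point to an edge at the vertex of its piece. Evaluating $b\circ\lambda$ on the vertices of lifted singular simplices defines a cocycle $c_N$ on $N$. On a hyperbolic piece this is the volume cocycle of ideal straightening, and on a Seifert piece it vanishes. Therefore
\begin{equation}\label{eq:eval}
\langle c_N,[N]\rangle=\|N\|.
\end{equation}
We use the same notation for disjoint unions of such manifolds.

Let $f\colon K\to N$ be a map from a finite complex with components $K_i$. Write $H_i$ for the image of $\pi_1(K_i)$, and $\widetilde f_i\colon\widetilde K_i\to\widetilde N$ for a lift of $f$ to the universal cover of $K_i$.

\begin{lemma}\label{lem:free}
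Suppose that each $H_i$ is free, and that the image of $\lambda\circ\widetilde f_i$ lies in an $H_i$-invariant subtree $\T_i$ on whose edges $H_i$ acts freely. Then $f^*c_N$ is extendable.
\end{lemma}

\begin{proof}
Let $(X,K)$ be independent. After adding arcs we may assume that $X$ is connected. Then $\pi_1(X)$ arises from the free product of the $\pi_1(K_i)$ by adding generators and $m$ relations. By independence, the exponent sums of the new generators form a matrix of rank $m$.

Let $H$ be the free product of the $H_i$, which is a free group. Consider those $\rho\in\operatorname{Hom}(H,SL_2(\C))$ that induce a flat bundle on $K$ which extends over $X$. They form a constructible set. By Theorem~\ref{thm:GR} it contains the Zariski dense set $\operatorname{Hom}(H,SU(2))$, so it is dense in the Euclidean topology.

Take $\rho$ in this set, and any $\rho$-equivariant maps $\xi$ from the edges of the $\T_i$ to $\C P^1$. These data give a discontinuous section of a flat $\C P^1$-bundle over $K$. Applying $V$ to the values of the section at the vertices of a simplex gives a cocycle on $K$. This cocycle extends to $X$, because the bundle and the section do. It now suffices to approximate $f^*c_N$ pointwise by such cocycles. We do this for each $i$ separately.

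Give the non-hyperbolic vertices $v$ of $\T_i$ spheres $S_v$ as well, equivariantly. To do so, embed the free group $\operatorname{Stab}_{H_i}(v)$ in $PSL_2(\R)$, and mark the edges at $v$ by distinct points in generic orbits on the real circle. Define $p_v$ as before. Since $V$ vanishes on a circle, $b(e_0,\dots,e_3)$ is the value of $V$ at $(p_u(e_0),\dots,p_u(e_3))$ for a center $u$ of either kind.

For each edge $e$ and endpoint $v$, choose a M\"obius coordinate $z_{v,e}$ on $S_v$ that vanishes at $p_v(e)$. This can be done equivariantly, as $H_i$ acts freely on edges. For $t\neq0$, identify the spheres at the two ends $v,w$ of each edge $e$ by $z_{v,e}z_{w,e}=t^2$. We obtain a single sphere with an action $\rho_t$ of $H_i$. Let $\xi_t(e)$ be the point $z_{v,e}=z_{w,e}=t$.

The markings on each sphere are distinct. So, by induction on the distance from $u$ to $e$, we have $\xi_t(e)\to p_u(e)$ in $S_u$ as $t\to0$, for every vertex $u$. At a center, no three of the four limits agree. Hence
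\[ V\big(\xi_t(e_0),\dots,\xi_t(e_3)\big)\longrightarrow b(e_0,\dots,e_3). \]
If an edge is repeated, both sides are zero.

Finally, fix finitely many quadruples and a small $t$. Lift the actions $\rho_t$ to $SL_2(\C)$ and move them slightly into our dense set. Keep $\xi_t$ on one edge of each orbit, and extend it equivariantly. The finitely many values of $V$ change arbitrarily little.
\end{proof}

\begin{proposition}\label{prop:extend}
If all components of $N$ have $b_1>0$, then $f^*c_N$ is extendable for every $f\colon K\to N$.
\end{proposition}

\begin{proof}
The $H_i$ are resolvable by Theorem~\ref{thm:resolvable}, since finitely generated subgroups inherit resolvability. We induct on their maximal level. If it is positive, apply Lemma~\ref{lem:cyclic} to the homomorphisms $H_i\to\Z$ from the definition of level, taking zero on the $H_i$ of smaller level.

So assume that all $H_i$ are free. Let $\T_i$ be the smallest subtree containing the image of $\lambda\circ\widetilde f_i$. It has finitely many $H_i$-orbits of edges, because $K_i$ is compact. The edge stabilizers in $H_i$ are free and abelian, hence cyclic. The lower central series $\gamma_nH_i$ has trivial intersection and torsion-free quotients. So for some $n$, each $\gamma_nH_i$ acts freely on the edges of $\T_i$.

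We show that $p^*f^*c_N$ is extendable for every map $p\colon K'\to K$ from a finite complex. We induct on the maximal Hirsch length of the images of the groups of the components of $K'$ in the groups $H_i/\gamma_nH_i$. Length zero is Lemma~\ref{lem:free}. A nontrivial image maps onto $\Z$, so Lemma~\ref{lem:cyclic} gives the inductive step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Let $N$ be the disjoint union of the prime summands of $Y_0$ that have positive simplicial volume. They have $b_1>0$, and $\|N\|=\|Y_0\|$. Join them by arcs to form a complex $X_0$. Collapsing gives a map $Y_0\to X_0$ that sends $[Y_0]$ to $[N]$.

The cobordism $W$ deformation retracts to $Y_0$ with 1-cells and 2-cells attached. Attach these cells to $X_0$ through the collapse map. We obtain an independent pair $(X,N)$ and a map $g\colon W\to X$ with $g_*[Y_1]=g_*[Y_0]=[N]$. By Proposition~\ref{prop:extend}, $c_N$ extends to a cocycle $c$ on $X$ with values in $[-1,1]$. By \eqref{eq:eval},
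\[ \|Y_0\|=\langle c_N,[N]\rangle=\langle g^*c,[Y_1]\rangle\leq\|Y_1\|. \qedhere \]
\end{proof}

\section{Proof of Theorem \ref{thm:finite}}\label{sec:finite}

Suppose that $Y\geq Y_0$ and that $Y_0$ has $j$ prime summands. Each summand has a nontrivial finite quotient of its fundamental group \cite{He}. Let $d$ be the order of the product of these quotients. In the corresponding cover, the graph dual to the lifted summing spheres has $b_1\geq d(j/2-1)$. So $j$ is bounded, by Lemma~\ref{lem:bounds}(1).

If the theorem fails, we therefore find pairwise non-homeomorphic irreducible summands $N_1,N_2,\dots$ of manifolds $Y_0$ as in its statement. We pass to subsequences freely. By Lemma~\ref{lem:wellordered} we may assume that all $N_n$ have the same hyperbolic pieces. In particular they are not hyperbolic.

A spherical manifold is covered by a lens space with degree at most $60$. A torus bundle with Anosov monodromy $A$ has torsion on two generators, of order $|2-\operatorname{tr}A|$. So Lemma~\ref{lem:bounds}(3) leaves only finitely many manifolds of these two kinds.

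Thus either all $N_n$ are aspherical Seifert manifolds, or all have nontrivial JSJ decomposition with pieces of the following two types. A piece is \emph{rigid} if it is hyperbolic or the twisted $I$-bundle over the Klein bottle. It is \emph{fibered} if it is Seifert fibered over an orbifold with $\chi<0$. A Seifert manifold $N_n$ counts as a single fibered piece. Fix a prime $k\geq7$ for which Lemma~\ref{lem:char}(2) applies to all hyperbolic pieces.

\subsection*{Step 1: the number of pieces}
Assemble a cover of $N_n$, of degree $d$, from the $k$-characteristic covers in Lemma~\ref{lem:char}. Classes on a surface $\Sigma$ that vanish on $\partial\Sigma$ extend by zero to the whole cover. So the cover has $b_1\geq d\sum|\chi(O)|/7k$, where the sum runs over the bases of the fibered pieces. If $N_n$ is Seifert fibered, we get the same inequality by pulling back to a surface that covers the base.

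By Lemma~\ref{lem:bounds}(1), $\sum|\chi(O)|$ is bounded. This bounds the number of fibered pieces, their genera, and their numbers of cone points and boundary tori. It follows that the total number of pieces is bounded too.

\subsection*{Step 2: the cone orders}
The orientation characters of the bases vanish on the boundary tori. After passing to a double cover, which Lemma~\ref{lem:bounds}(2) allows, we may assume in this step that all bases are orientable. We may also assume that each cone order is constant or tends to infinity.

Suppose that a fibered piece $P$ has a cone point of order $p=p_1\to\infty$. Write $h$ for the fiber, $a_i,b_i$ for the handle generators, $d_i$ for boundary section curves, and $x_1,\dots,x_m$ for the loops around the cone points, with $x_i^{p_i}=h^{q_i}$. Put $\omega=e^{2\pi\sqrt{-1}/p}$. For large $n$ we construct flat unitary bundles $E_0,E_1,E_2,F$ over $P$, of bounded rank, such that:
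\begin{itemize}
\item[(a)] $h$ acts trivially on each $E_j$, and neither $E_j|_{\partial P}$ nor the conjugacy classes of $x_2,\dots,x_m$ depend on $j$;
\item[(b)] $x_1$ has eigenvalues $\omega^{n_1+j},\omega^{n_2-j},\omega^{n_3},\dots$ on $E_j$, for integers $n_i$ independent of $j$;
\item[(c)] $E_0\oplus F$ extends to a flat bundle over $N_n$.
\end{itemize}

If $P=N_n$, take $F=0$ and use $SO(3)$. The base has positive genus or at least three cone points. In the first case, every rotation is a commutator. In the second, send $x_2,x_3$ to rotations of the right orders through angles in $[2\pi/3,\pi]$. As their axes vary, their product takes every angle in $[\pi/3,\pi]$. In both cases we send the remaining generators to the identity, and $x_1$ can be a rotation through any multiple of $2\pi/p$ in that interval.

Now let $\partial P\neq\emptyset$, and fix $\zeta$ with $\zeta^k=1$. We seek representations into $SU(k)$ in which $h$ acts as $\zeta$ and each $d_i$ has all $k$-th roots of unity as eigenvalues. For a matrix $X\in SU(k)$ with $X^{p_i}=\zeta^{q_i}$, we may choose $k-1$ of the eigenvalues freely among the $p_i$-th roots of $\zeta^{q_i}$. So we can choose such matrices for $x_2,\dots,x_m$ that converge to non-scalar limits as $n\to\infty$.

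Since $\chi(O)<0$, there is a generator other than $h,d_1,x_1$. A generic conjugate of a non-scalar matrix has no zero off-diagonal entry in an eigenbasis of $d_1$. So we can arrange that the limiting images of the generators other than $x_1$ form an irreducible tuple. Let the $a_i,b_i$ vary freely, and let the other entries vary in their conjugacy classes. At an irreducible tuple, the map that computes $x_1$ from the surface relation is a submersion to $SU(k)$. Hence for large $n$ its image contains a fixed open set. That set contains matrices with $X^p=\zeta^{q_1}$. For $\zeta=1$ it contains three as in (b), and these give $E_0,E_1,E_2$.

The sum of these representations over all $\zeta$ restricts on each boundary torus $T$ to the regular representation of $H_1(T;\Z/k)$. The same construction works on every piece with an unbounded cone order. The other pieces are of finitely many types, and on them we use the permutation representations of $k$-characteristic covers. Suitable multiples of all these bundles agree on the JSJ tori. This gives $F$ and (c).

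Let $\widehat E_j$ be the bundle over $N_n$ obtained by replacing $E_0$ with $E_j$. Then $\cs(\widehat E_j)-\cs(\widehat E_0)$ is the invariant of $E_j\cup E_0$ over the double $P\cup-P$. This bundle comes from the base orbifold. So it extends over the mapping cylinder of the Seifert fibration with its cone points removed, which is a cobordism to a union of lens spaces. By (a), only the two lens spaces belonging to $x_1$ contribute. On such a lens space the character $x_1\mapsto\omega^\nu$ has invariant $\pm\nu^2\ell$, where $\ell\in\Q/\Z$ has order $p$. By (b),
\[ \cs(\widehat E_0)-2\cs(\widehat E_1)+\cs(\widehat E_2)=\pm4\ell. \]
By Lemma~\ref{lem:bounds}(2) the left side lies in a fixed finite set. This contradicts $p\to\infty$, so the cone orders are bounded.

If the $N_n$ are Seifert fibered, they now have covers of bounded degree that are circle bundles over orientable surfaces. Lemma~\ref{lem:bounds}(3) bounds their Euler numbers, so there are only finitely many $N_n$, a contradiction. We may therefore assume that the $N_n$ consist of the same pieces, arranged in the same graph, and differ only in their gluing maps.

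\subsection*{Step 3: the gluing maps}
We say that a piece \emph{offers} a slope $s$ on a boundary torus $T$ if some finite cover carries a class in $H^1(-;\Z)$ with three properties. It vanishes on all boundary tori not over $T$, it vanishes on all lifts of $s$, and it is nonzero on some torus over $T$.

A fibered piece offers its fiber: use a vertical annulus joining two tori over $T$ in a cover $\Sigma\times S^1$. The twisted $I$-bundle offers the fibers of both its fibrations, as one sees in the cover $T^2\times I$.

A hyperbolic piece offers every sufficiently long slope $s$. Indeed, fill $T$ along $s$ and the other cusps along long slopes. The resulting hyperbolic group is virtually special \cite{Ag13}, and the cores generate a malnormal family. By the malnormal special quotient theorem \cite{Wi}, killing suitable high powers of the other cores leaves a virtually special hyperbolic group. In it the core of $T$ still has infinite order \cite{Os}, so it generates a virtual retract \cite{HW}. The retraction gives the required class.

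Fix one offered slope on each boundary torus of a fibered piece, namely the fiber, and two on each boundary torus of a rigid piece. By Lemma~\ref{lem:char}(1) we can fix $K$-characteristic covers $P'$ of all pieces $P$, for a single $K$, that carry the corresponding classes. We take $P'=\Sigma\times S^1$ for fibered $P$. Dividing by $K$ identifies the homology of a boundary torus of $P'$ with that of the torus below. Write $s^*$ for a primitive class vanishing on a slope $s$.

\begin{claim}
There is an integer $\mu>0$, independent of $n$, with the following property. Let $u\in H^1(P';\Z)$ and $D\geq1$. For each boundary torus $\tau$ of $P'$, let $s_\tau$ be one of the fixed slopes offered from the other side, and let $w_\tau=c_\tau s_\tau^*$ satisfy $w_\tau\equiv u|_\tau$ modulo $D$. Then $D$ divides $\mu I$, where
\[ I=\frac1D\sum_\tau\langle u\cup w_\tau,[\tau]\rangle\in\Z. \]
\end{claim}

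The class offering $s_\tau$ has nonzero restrictions $a_{\tau,j}s_\tau^*$, indexed by a finite set $J_\tau$ of boundary tori. For each $\mathbf j\in\prod_\tau J_\tau$, take a copy of $P'$ with the class $m_{\mathbf j}u$, where $m_{\mathbf j}=\prod_\tau a_{\tau,j_\tau}$. For each $\tau$ and each tuple $(j_\sigma)_{\sigma\neq\tau}$, take a copy of the cover of the neighboring piece. Equip it with its offering class multiplied by $c_\tau\prod_{\sigma\neq\tau}a_{\sigma,j_\sigma}$. Glue its torus $j_\tau$, which carries $m_{\mathbf j}w_\tau$, to the torus $\tau$ of the copy $\mathbf j$.

All unglued tori carry the zero class. Add copies with the zero class, and complete the gluing to a cover $N'$ of $N_n$ of bounded degree. The classes agree modulo $D$, so they combine to a class $\xi\in H^1(N';\Z/D)$. Its Bockstein is the Mayer--Vietoris coboundary of the classes $m_{\mathbf j}(u|_\tau-w_\tau)/D$. Hence
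\[ \langle\xi\cup\delta\xi,[N']\rangle=\pm I\sum_{\mathbf j}m_{\mathbf j}^2\pmod D. \]
The positive integer $\sum m_{\mathbf j}^2$ takes only finitely many values. The claim follows from \eqref{eq:link} and Lemma~\ref{lem:bounds}(2).

We apply the claim twice. First let $s\neq s'$ be fixed slopes offered from the two sides of a JSJ torus, and let $D$ be their intersection number. Then $s^*\equiv\kappa s'^*$ modulo $D$, with $\kappa$ prime to $D$. Let $u$ be the class offering $s$, with restrictions $a_\tau s^*$, and put $w_\tau=a_\tau\kappa s'^*$. Then $I=\pm\kappa\sum a_\tau^2$, so $D$ is bounded.

This leaves finitely many gluing maps between two rigid pieces. On any other JSJ torus it leaves finitely many gluing maps up to Dehn twists along the fibers of the adjacent fibered pieces. Here we use that adjacent fibered pieces have different fibers. So we may assume that $N_n$ is obtained from one fixed gluing by such twists. A twist along a vertical annulus moves a Dehn twist from one boundary torus of $P$ to another. Hence $N_n$ is determined by the total numbers $t_P\in\Z$ of twists on the fibered pieces $P$, and it remains to bound these.

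On each boundary torus of a fibered piece $P$, choose a fixed slope offered from the other side that differs from the fiber. Let $L$ be a common multiple of the intersection numbers of these slopes with the fiber. It does not depend on $n$. On each boundary torus $\tau$ of $P'=\Sigma\times S^1$, let $w_\tau$ be the multiple of $s_\tau^*$ that takes the value $L$ on the fiber. Put $e=\sum_\tau w_\tau(\tau\cap\partial\Sigma)$.

Each twist on $P$ changes $e$ by the same nonzero amount, and twists on other pieces do not change it. So it suffices to bound $D=|e|$, which we assume to be nonzero. There is a class $u$ on $P'$ that equals $w_\tau$ on all tori but one. On the last it differs from $w_\tau$ by $e$ times a primitive class vanishing on the fiber. Then $I=\pm L$, so $D$ divides $\mu L$. Thus there are only finitely many $N_n$, and this contradiction proves Theorem~\ref{thm:finite}.\qed

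\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:knots}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem~\ref{thm:volume} the sequence $\|Y_n\|$ is nonincreasing. By Lemma~\ref{lem:wellordered} it is eventually constant. Theorem~\ref{thm:finite}, applied to $Y_1$, shows that some oriented homeomorphism type occurs infinitely often. Every term between two of its occurrences has the same type, by antisymmetry \cite[Theorem 1.2]{Gh}. For aspherical manifolds, \cite{FMZ} suffices here.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
The unknot has simplicial volume zero and no other predecessor \cite{Go}, so we may assume that all knots involved are nontrivial. Let $E$ be the exterior of the figure-eight knot. Put $Y_K=E(K)\cup-E$, matching meridians and matching longitudes. Then $Y_K$ is irreducible, $b_1(Y_K)=1$, and $\|Y_K\|=\|E(K)\|+\|E\|$.

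Gluing $-E\times[0,1]$ to the exterior of a ribbon concordance shows that $K\geq J$ implies $Y_K\geq Y_J$. So the first statement follows from Theorem~\ref{thm:volume}.

For a descending sequence, Theorem~\ref{thm:main} shows that there are only finitely many manifolds $Y_{K_n}$. The exterior $E(K_n)$ is the complement of a JSJ piece of $Y_{K_n}$, so there are finitely many exteriors. By \cite{GL} there are finitely many knots $K_n$, and by \cite{Ag22} the sequence is eventually constant.
\end{proof}

\section{Proof of Theorem \ref{thm:resolvable}}

All manifolds in this section are oriented. A compact 3-manifold is \emph{resolvable} if the fundamental groups of its components are. For $\phi\in H^1(Z;\Z)$, let $Z_\phi$ denote the associated $\Z$-cover, which may be disconnected.

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item Finitely generated subgroups and finite free products of groups of level at most $\alpha$ have level at most $\alpha$.
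\item Let $Z$ be a compact 3-manifold. If every compact subset of $Z_\phi$ lies in a resolvable compact submanifold, then $Z$ is resolvable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We induct on $\alpha$. For subgroups, restrict the homomorphism to $\Z$. For free products, combine the homomorphisms on the factors. By Kurosh's theorem, the kernel is a free product of a free group and conjugates of their kernels.

(2) A finitely generated subgroup of $\ker\phi$ is finitely presented \cite{Sco}. So its inclusion factors through the fundamental group of a compact submanifold of $Z_\phi$, and it embeds in a resolvable group.
\end{proof}

Let $Q$ be a finitely generated group and $\Sigma$ a finite set of nontrivial finitely generated subgroups. The pair $(Q,\Sigma)$ has \emph{depth $0$} if $\Sigma$ is empty. For $\alpha>0$, it has \emph{depth at most $\alpha$} if there is a homomorphism $\psi\colon Q\to\Z$ with the following property. The pair $(Q',\Sigma')$ has depth less than $\alpha$ whenever $Q'\subset\ker\psi$ is finitely generated and $\Sigma'$ is a finite set of $Q$-conjugates of members of $\Sigma$, all contained in $Q'$. Depth at most $1$ means that some $\psi$ is nonzero on every member of $\Sigma$.

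\begin{lemma}\label{lem:depth}
If $Q$ is resolvable, then $(Q,\Sigma)$ has a depth.
\end{lemma}

\begin{proof}
Induction on the level reduces us to free $Q$. Choose $n$ so that $\gamma_nQ$ contains no member of $\Sigma$. Now treat all pairs $(Q',\Sigma')$ inside $Q$ by induction on the Hirsch length of the image of $Q'$ in $Q/\gamma_nQ$. If this length is zero, then $\Sigma'$ is empty. Otherwise the image maps onto $\Z$.
\end{proof}

A \emph{joint} is a pair $(M,R)$, where $M$ is a compact connected 3-manifold and $R\subset\partial M$ is a compact $\pi_1$-injective subsurface. The components of $R$ are its \emph{feet}. To \emph{attach} it to a compact 3-manifold $B$ is to identify $R$ with a $\pi_1$-injective subsurface of $\partial B$. Then $B$ and $M$ are $\pi_1$-injective in the union. A joint is \emph{harmless} if attaching it to a resolvable manifold always gives a resolvable manifold.

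\begin{proposition}\label{prop:joint}
Let $(M,R)$ be a joint with $R\neq\partial M$, with $\chi(M)\leq\chi(R)$, and with no simply connected foot. Assume the following for every nonzero $\theta\in H^1(M;\Z)$, where $R_\theta\subset M_\theta$ denotes the preimage of $R$.

Every compact subset of $M_\theta$ is covered by $\pi_1$-injective submanifolds $A_1,\dots,A_s$ with disjoint interiors, such that each
\[ \big(A_i,\;A_i\cap(R_\theta\cup A_1\cup\dots\cup A_{i-1})\big) \]
is a harmless joint.

Then $(M,R)$ is harmless.
\end{proposition}

\begin{proof}
Let $R_1,\dots,R_k$ be the feet. We begin with a dimension count.
\begin{itemize}
\item[$(*)$] Given nonzero classes $\psi_i\in H^1(R_i;\Q)$, there is a nonzero $\theta\in H^1(M;\Q)$ with $\theta|_{R_i}=c_i\psi_i$ for some $c_i\in\Q$.
\end{itemize}
Indeed, $R\neq\partial M$ implies $b_2(R)\leq b_2(M)$. So the solutions $(\theta,c_1,\dots,c_k)$ form a space of dimension at least
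\[ b_1(M)+k-b_1(R)=1+b_2(M)-b_2(R)+\chi(R)-\chi(M)\geq1. \]
A nonzero solution has $\theta\neq0$.

A \emph{network} $Z$ consists of a resolvable \emph{base} $B$ with finitely many copies of $(M,R)$ attached along disjoint feet. These copies are its joints, and the components of $B$ are its \emph{blocks}. We will show that every network is resolvable.

For $\phi\in H^1(Z;\Z)$, a \emph{$\phi$-successor} of $Z$ is a network in $Z_\phi$ of the following kind. Its base is a compact $\pi_1$-injective submanifold of the preimage of $B$. Its joints are lifts of joints on which $\phi$ vanishes. An iterated successor is a \emph{descendant}. Cutting $B$ along a $\pi_1$-injective surface dual to $\phi$ shows that the base of a successor can be taken arbitrarily large.

\emph{If all $\phi$-successors are resolvable, then so is $Z$.} To see this, consider a compact subset of $Z_\phi$. Cover its part over the joints with $\phi\neq0$ by submanifolds $A_i$ as in the hypothesis. Choose a successor that contains the rest of the set and the intersections of the $A_i$ with the preimage of $B$. The $A_i$ are $\pi_1$-injective in $Z_\phi$, so they can be attached to the successor one after another. The result is resolvable, and Lemma~\ref{lem:closure}(2) applies.

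Let $E$ be a set of joints of $Z$. We define inductively when $E$ is \emph{removable}. The empty set is removable. A set $E$ is removable if, for some $\phi$, the set of joints over $E$ is removable in every $\phi$-successor. Induction on this definition gives two facts.
\begin{itemize}
\item[(i)] If the set of all joints is removable, then $Z$ is resolvable.
\item[(ii)] Suppose that $E'\subset E$ is removable, and that the set of joints over $E$ is removable in every descendant with no joints over $E'$. Then $E$ is removable.
\end{itemize}
We need one more observation.
\begin{itemize}
\item[(iii)] Suppose that the feet are labeled by elements of an abelian group. In proving removability, we may assume that there is a function $h$ on joints and blocks such that each label equals $h(\text{joint})-h(\text{block})$.
\end{itemize}
Indeed, $Z$ maps to the graph whose vertices are the joints and blocks and whose edges are the feet. For each foot of $Z$ in turn, pass to successors for the class given by the indicator cochain of the edges over that foot. Afterwards all these cochains are coboundaries, and hence so is the labeling.

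A \emph{control} for $E$ assigns to each block $v$ a pair $(Q_v,\Sigma_v)$ and a homomorphism $\pi_1(v)\to Q_v$. We require that feet of joints in $E$ map onto conjugates of members of $\Sigma_v$, and that all other feet map trivially. Descendants inherit controls by composition. By Lemma~\ref{lem:depth}, the identity maps give a control for the set of all joints in which every pair has a depth. So by (i) it suffices to prove the following.

\begin{claim}
If $E$ has a control in which all pairs have depth at most $\alpha$, then $E$ is removable.
\end{claim}

\emph{The case $\alpha\leq1$.} Each block $v$ has a class $\psi_v$ that is nonzero on the feet of joints in $E$ and zero on the other feet. For each $e\in E$, choose $\theta_e$ by $(*)$. It restricts to $c_F\psi_v$ on each foot $F$ of $e$, where $v$ is the block containing $F$. By (iii) we may assume that there are heights $h\in\Z$ and scalars $x\in\Q^\times$ such that, for all these feet,
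\[ h(e)=h(v)\text{ and }x_v=c_Fx_e\ \text{ if }c_F\neq0,\qquad h(e)=h(v)+1\ \text{ if }c_F=0. \]
Let $m$ be the greatest height of a joint in $E$. Take the class $x_e\theta_e$ on the joints in $E$ of height $m$, the class $x_v\psi_v$ on the blocks of height $m$, and zero on all other joints and blocks. These classes agree on every foot. So a multiple of them is the restriction of some $\phi\in H^1(Z;\Z)$.

A $\phi$-successor inherits all our data and has no joint over $E$ of height $m$. Induction on the number of heights occurring in $E$ finishes this case.

\emph{The case $\alpha\geq2$.} We induct on $\alpha$. Call a block \emph{deep} if its pair has depth exactly $\alpha$, and let $\psi_v$ be the class on it given by the definition of depth. By (iii) we may assume that there are integer heights with the following property. For each foot $F$ of a joint $e\in E$, lying on a block $v$,
\[ h(e)=\begin{cases}h(v)-1&\text{if $v$ is deep and }\psi_v|_F=0,\\ h(v)&\text{otherwise.}\end{cases} \]
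Descendants inherit this structure. Let $E'$ be the set of joints in $E$ of the greatest height $m$. By (ii) and induction on the number of heights, it suffices to show that $E'$ is removable.

On a deep block of height $m+1$, the class $\psi_v$ vanishes on every foot. So these classes extend by zero to some $\phi\in H^1(Z;\Z)$. In any $\phi$-successor we define a control for the joints over $E'$ as follows.
\begin{itemize}
\item Over a deep block of height $m+1$, use the image of the new block in $\ker\psi_v\subset Q_v$, together with the images of its feet that belong to joints over $E'$. This pair has depth less than $\alpha$.
\item Over a deep block of height $m$, use the homomorphism $\psi_v$ to $\Z$. It is nonzero exactly on the feet of joints over $E'$, so the depth is at most $1$.
\item Over any other block of height $m$, keep the given control. Its depth is less than $\alpha$, and all feet of joints over $E$ on this block belong to joints over $E'$.
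\item The remaining blocks carry no feet of joints over $E'$. Use the trivial group.
\end{itemize}
All depths are less than $\alpha$, so the inductive hypothesis applies in every $\phi$-successor. Hence $E'$ is removable. This proves the claim and the proposition.
\end{proof}

\begin{lemma}\label{lem:surface}
Let $T$ be a compact connected surface, and let $C\subset\partial T$ be a disjoint union of arcs and of circles essential in $T$. Then $(T\times I,C\times I)$ is harmless.
\end{lemma}

\begin{proof}
If $T$ is closed, we merely add a component whose group has level at most $1$. If $C\neq\partial T$, then $T$ collapses to the union of $C$ and a graph, and Lemma~\ref{lem:closure}(1) applies.

In the remaining case $C=\partial T\neq\emptyset$, so $\chi(T)\leq0$, and we use Proposition~\ref{prop:joint}. For $\theta\neq0$, every component of $T_\theta$ is noncompact. So $T_\theta$ is exhausted by compact $\pi_1$-injective subsurfaces whose components fall under the case $C\neq\partial T$.
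\end{proof}

\begin{proposition}\label{prop:sutured}
Let $(M,R_-,R_+)$ be a connected taut sutured manifold with $R_-$ and $R_+$ nonempty. Then $(M,R_-)$ is harmless.
\end{proposition}

\begin{proof}
Removing neighborhoods of product discs and product annuli from $M$ does not change the homotopy type of $B\cup_{R_-}M$. Products are harmless, and the guts again have nonempty $R_\pm$. So $M$ is harmless if its guts are. We may thus assume that $M$ is reduced and induct on its complexity.

As $M$ is irreducible and not a ball, no component of $R_\pm$ is simply connected. Tautness then gives $\chi(R_-)=\chi(R_+)=\chi(M)$. It remains to check the last hypothesis of Proposition~\ref{prop:joint}.

Let $\theta\neq0$, and take $T$ and $M'$ from Theorem~\ref{thm:gabai}. By part (3) of that theorem, every component of $M'$ meets both the positive and the negative copy of $T$. So it has nonempty $R_\pm$, and it is harmless by part (1) and induction.

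The cover $M_\theta$ is a chain of copies $M'_j$ of $M'$, for $j\in\Z$. Number them so that $T_j=M'_{j-1}\cap M'_j$ belongs to the negative boundary of $M'_j$. Any compact subset lies in some $M'_a\cup\dots\cup M'_b$. First attach the components of a collar of $T_a$ in $M'_{a-1}$. These are harmless by Lemma~\ref{lem:surface} and Theorem~\ref{thm:gabai}(2). Then attach the components of $M'_a,\dots,M'_b$, in this order.

The copy $M'_j$ meets the preimage of $R_-$ and the earlier submanifolds in the union of $T_j$ and its own part of that preimage. Up to collars, this union is $R_-(M'_j)$. All these submanifolds are $\pi_1$-injective because $T$ is.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resolvable}]
Let $N$ be the manifold and let $0\neq\phi\in H^1(N;\Z)$. Choose a norm minimizing surface $S$ dual to $\phi$ with no nonempty null-homologous union of components. Then $S$ is $\pi_1$-injective. Cutting along it gives a taut sutured manifold $M$, all of whose components have nonempty $R_\pm$.

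Every compact subset of $N_\phi$ lies in a submanifold obtained from $S\times I$ by attaching finitely many copies of $M$ along $R_-$, one after another. Such a submanifold is resolvable by Lemma~\ref{lem:surface} and Proposition~\ref{prop:sutured}. By Lemma~\ref{lem:closure}(2), so is $N$.
\end{proof}

\end{document}
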